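\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ta}{\tilde a}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sech}{sech}

\title[A mass-critical threshold manifold]{A Threshold Manifold for the
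Mass-Critical Schr\"odinger Equation in One Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The focusing quintic Schr\"odinger equation on the line has an explicit blow-up
solution $S$ of minimal mass. We prove that every solution starting $H^1$-close
to $S$ scatters, blows up at the log-log rate, or blows up at exactly the
pseudo-conformal rate.

Data of the third kind are nowhere dense in $H^1$. In
$H^2\cap\la x\ra^{-2}L^2$ they form, near $S$, a $C^1$ manifold of codimension
one that separates the other two regimes. This establishes the conjectured
threshold character of pseudo-conformal blow-up near $S$ in one dimension. It
also gives a complete list of the forward dynamics near the ground state in the
virial space.

The proof adapts Beceanu's treatment of the time-dependent linearized equation.
It combines this with a normal form for the degenerate mode and a Dirichlet
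approximation of the radiation.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
We study the focusing mass-critical equation
\begin{equation}\label{NLS}
i\partial_tu+\partial_x^2u+F(u)=0,\qquad F(u)=|u|^4u,\qquad x\in\R .
\end{equation}
The ground state $Q(x)=3^{1/4}\sech^{1/2}(2x)$ solves $Q''-Q+Q^5=0$. It
generates the soliton $e^{it}Q$ and the blow-up solution
\[
S(t,x)=|t|^{-1/2}e^{-i/t+ix^2/(4t)}Q(x/|t|),\qquad t<0 .
\]
A solution \emph{scatters} if it is global forward in time with finite forward
$L^6_{t,x}$ norm. It blows up at time $T$ at the \emph{log-log rate} if
$\|\partial_xu(t)\|_2^2\simeq(T-t)^{-1}\log|\log(T-t)|$ near $T$. Put
\[
\Sigma=H^1\cap\la x\ra^{-1}L^2,\qquad X=H^2\cap\la x\ra^{-2}L^2 .
\]

\begin{theorem}[Main result]\label{main}
There is an open neighborhood $\cU$ of $S(-1)$ in $H^1(\R)$ and a partition
$\cU=\cS\cup\cL\cup\cN$ with the following properties. Let $u$ solve
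\eqref{NLS} with $u(-1)=u_0$.
\begin{enumerate}
\item[1.] If $u_0\in\cS$, then $u$ scatters.
\item[2.] If $u_0\in\cL$, then $u$ blows up in finite time at the log-log rate.
\item[3.] If $u_0\in\cN$, then $u$ blows up at a finite time $T$ and
\begin{equation}\label{pcrate}
\lim_{t\to T}(T-t)\|\partial_xu(t)\|_2\quad\text{exists in }(0,\infty).
\end{equation}
Moreover, $u(t)-e^{i\vartheta(t)}\tilde S(t)\to u^*$ in $L^2$, where
$\vartheta$ is real, $u^*\in H^1$, and $\tilde S$ is obtained from $S$ by
scaling, space-time translation and a Galilean boost.
\item[4.] $\cS$ and $\cL$ are open, and $\cN$ is nowhere dense in $H^1$.
\item[5.] In a neighborhood of $S(-1)$ in $X$, the set $\cN$ is a $C^1$
submanifold of $X$ of codimension one. One side of it lies in $\cS$ and the
other in $\cL$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
A solution of \eqref{NLS} whose data are sufficiently close to $Q$ in $\Sigma$
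does exactly one of the following forward in time:
\begin{enumerate}
\item[(a)] it scatters;
\item[(b)] it blows up at the log-log rate;
\item[(c)] it blows up at the rate \eqref{pcrate};
\item[(d)] it is global and, up to $o_{L^2}(1)$, is the sum of a free wave and
a soliton multiplied by a time-dependent phase;
\item[(e)] it is global and $\|u(t)\|_6^6\simeq t^{-1}\log\log t$ as
$t\to\infty$.
\end{enumerate}
The data leading to (a) or (b) are open and dense in this neighborhood.
\end{corollary}

No parity is assumed, and there is no unproved spectral hypothesis. The results
are local and one-dimensional. The manifold structure is asserted only in $X$.

\subsection{Background and history of the problem}
Equation \eqref{NLS} conserves
\[
M(u)=\|u\|_2^2,\qquad E(u)=\tfrac12\|\partial_xu\|_2^2-\tfrac16\|u\|_6^6,
\qquad \mathcal P(u)=\Im\int\bar u\,\partial_xu .
\]
Its symmetries are scaling, translations, boosts, phase rotations and the
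pseudo-conformal map
\begin{equation}\label{pc}
u\mapsto t^{-1/2}e^{ix^2/(4t)}u(-1/t,x/t),\qquad t>0,
\end{equation}
which sends $S$ to $e^{it}Q$. Let $M_0=M(Q)$. Solutions with $M<M_0$ are global
by Weinstein \cite{W1} and scatter by Dodson \cite{Dod}. Merle \cite{Mer} proved
that $S$ is, up to symmetries, the only $H^1$ blow-up solution with $M=M_0$.
Negative energy data in $\Sigma$ lead to blow-up \cite{Gla}.

\subsection{Stable and unstable blow-up}
Perelman \cite{Per} constructed log-log solutions of \eqref{NLS}. Merle and
Rapha\"el \cite{MR1,MR2,MR3,MR4,Rap} showed that, slightly above $M_0$, this
regime is open in $H^1$ and every other blow-up satisfies
$\|\partial_xu\|_2\gtrsim(T-t)^{-1}$. Their theory neither bounds that rate from
above nor shows that it is exceptional.

Bourgain--Wang \cite{BW} constructed solutions with the rate $(T-t)^{-1}$ and
mass above $M_0$, whose regular part vanishes to high order at the singular
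point. Such blow-up has been conjectured to be unstable and to occur on a
manifold of codimension one. See \cite{KS2}, where the conjecture is attributed
to Perelman, and \cite[Section 1.2]{MRS}. The survey \cite{MMRS} names the full
description of the flow near $Q$ as a main open problem.

The two closest results are the following. Krieger--Schlag \cite{KS2}
constructed, for \eqref{NLS}, a codimension-one set of pseudo-conformal blow-up
data in the measurable category. They did not obtain its uniqueness or
continuity, or the dynamics on either side. Merle--Rapha\"el--Szeftel \cite{MRS}
proved, in the planar radial setting, that small Bourgain--Wang solutions lie on
the boundary of both the scattering and the log-log sets. They noted that the
extension to the solutions of \cite{KS2} was open. Theorem \ref{main} treats all
data near $S$.

\subsection{Centre-stable manifolds}
In mass-supercritical problems the soliton has an exponentially growing mode.
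Schlag \cite{Sch} and Krieger--Schlag \cite{KS1} constructed stable manifolds in
that setting. Beceanu \cite{Bec} obtained an invariant centre-stable manifold in
the critical norm, and Nakanishi--Schlag \cite{NS} identified its role as a
threshold for radial data.

For \eqref{NLS} there is no such mode. Instead, the linearized operator has a
Jordan block of length four, so a perturbation $\delta$ of the soliton's mass
shifts its phase by $\delta t^3$. For the mass-critical gKdV equation, a
trichotomy and a $C^1$ threshold were obtained in \cite{MMR,MMNR}. Those results
are the model for our statement. Their proofs use monotonicity formulas that
reflect the one-way propagation of KdV waves.

\subsection{Setting and notations}
We regard $L^2(\R;\mathbb C)$ as a real space with $\la f,g\ra=\Re\int f\bar g$.
Let $\Lambda=\frac12+x\partial_x$ and
\[
L_+=-\partial_x^2+1-5Q^4,\quad L_-=-\partial_x^2+1-Q^4,\quad
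Lf=L_+\Re f+iL_-\Im f,\quad \cA=-iL .
\]
Let $\rho$ be the even, exponentially decaying solution of $L_+\rho=x^2Q/4$.
Then
\[
L_-Q=L_+Q'=0,\quad L_+\Lambda Q=-2Q,\quad L_-(x^2Q)=-4\Lambda Q,\quad
L_-(xQ)=-2Q',
\]
and $e_0:=\la\rho,Q\ra=\frac18\|xQ\|_2^2=-\frac18\la x^2Q,\Lambda Q\ra=E(S)$.
The generalized kernel of $\cA$ has the basis
\begin{equation}\label{basis}
iQ,\quad\Lambda Q,\quad ix^2Q,\quad\rho,\quad Q',\quad ixQ .
\end{equation}
We denote by $P_c$ the projection along this kernel onto the functions
orthogonal to $i\varphi$ for every $\varphi$ in \eqref{basis}. We use the norms
\[
|f|_{\loc}=\|\la x\ra^{-2}f\|_\infty,\quad
\|f\|_+=\|\la x\ra^2f\|_2,\quad
\|f\|_-=\|\la x\ra^{-5}f\|_2,\quad
\|f\|_*=\|\partial_xf\|_2+|f|_{\loc},
\]
and the integrable kernel $k(t)=|t|^{-1/2}\la t\ra^{-1}$. The symbols $O_\loc$
and $O_-$ refer to the first and third norms.

\subsection{Proof outline}
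Two ideas come from \cite{Bec}. The first is to keep the varying frequency of
the soliton inside the linear propagator. Its deviation from a constant then
needs only to be small in $L^\infty_t$, and the phase may drift without bound.
The second is to estimate each solution in a decaying norm, but to compare two
solutions in a norm that allows growth.

We modulate by the full symmetry group, which leaves one degenerate coordinate
$a$. A quadratic correction $\ta$ of $a$ has cubic time derivative (Lemma
\ref{modul}). A cancellation in this equation was found in \cite{KS2} by
distorted Fourier analysis; here it follows from a conservation law of the
linearized flow. It makes the energy of the bubble almost conserved, and the
$H^1$ dynamics reduce to a perturbation of $dp/d\tau=p^2-1$. The three regimes
correspond to $p$ falling below $1$, rising above $1$, or staying near $1$.

For data in $\cN\cap X$ we apply \eqref{pc} and prove that the radiation decays
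locally like $t^{-3/2}$. Two solutions at distance $\delta$ can then be compared
up to time $\delta^{-1/3}$, when $\ta=O(\delta^{7/6})$ for both. This yields
statements 4 and 5.

\subsection{Linear results}
Call an operator \emph{localized} if it is bounded from $\la x\ra^nL^2$ to
$\la x\ra^{-n}H^1$ for every $n$. Part 1 of the next proposition goes back to
Buslaev--Perelman \cite{BP}, who also used it to handle a varying frequency.

\begin{proposition}\label{Jprop}
There is an operator $\cJ=\cJ P_c=P_c\cJ$ that commutes with $\cA$, satisfies
$\cJ^2=-P_c$, and has the following properties.
\begin{enumerate}
\item[1.] $K=\cJ+i$ is localized.
\item[2.] $B=iK$ is symmetric, and $\la Bf,\cA f\ra=-4\int Q^4\Re f\Im f$ for
$f\in\la x\ra^nH^1$.
\item[3.] $\la(L-1-B)f,f\ra\gtrsim\|f\|_*^2$ for $f\in H^1\cap\Ran P_c$.
\item[4.] $\cJ=\mathrm{p.v.}\int\sigma^{-1}\varpi(\sigma)e^{\sigma\cA}P_c\,d\sigma$
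strongly on $H^1$, for an even Schwartz function $\varpi$.
\end{enumerate}
\end{proposition}

Fix a smooth $\chi$ with $\chi=0$ for $|x|\le1$ and $\chi=1$ for $|x|\ge2$. The
following is our one-dimensional counterpart of the time-dependent estimate of
\cite{Bec}.

\begin{theorem}\label{linear}
Let $A(t)$ be real with $|A|\le1$. Let $\eta,h\in C([t_0,t_1];H^1)$ and
\begin{equation}\label{lin}
\partial_t\eta=\cA\eta-iA(t)\eta+f+h .
\end{equation}
Let $z$ solve the free Dirichlet problem on the two half-lines,
\[
\partial_tz=i\partial_x^2z-i(1+A)z+\chi h\quad(x\ne0),\qquad z(t,0)=0,\qquad
z(t_0)=\chi\eta(t_0),
\]
and put $Z(t)=\|\la x\ra^{-1}\partial_xz(t)\|_\infty$. Then, with an absolute
constant, for almost every $t$,
\begin{multline*}
|P_c\eta(t)|_\loc\les k(t-t_0)|\eta(t_0)|_\loc+Z(t)\\
+\int_{t_0}^tk(t-t')\big(Z+\|f\|_++\|(1-\chi)h\|_2+|A||\eta|_\loc\big)(t')\,dt' .
\end{multline*}
\end{theorem}

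Both statements are proved in Section \ref{linsec}.

\section{The Nonlinear Result}

\subsection{Notations and preliminary results}
We use the following known facts.
\begin{enumerate}
\item[F1] (\cite{Caz}) Equation \eqref{NLS} is locally well posed in $L^2$,
$H^1$, $\Sigma$ and $X$, with the same lifespan. The flow between two fixed
times is a smooth local diffeomorphism of $H^1$ and of $X$. Scattering data form
an open subset of $L^2$.
\item[F2] (\cite{MR1}) Given $\delta>0$, there is $\delta'>0$ such that any
$f\neq0$ with $M(f)\le M_0+\delta'$ and $E(f)\le\delta'\|\partial_xf\|_2^2$ is
within $\delta$ of $Q$ in $H^1$ after scaling, translation and phase rotation.
\item[F3] (\cite{MR1}) The form
$H(f)=\|\partial_xf\|_2^2+\int xQ^3Q'\big(10(\Re f)^2+2(\Im f)^2\big)$
satisfies $H(f)\gtrsim\|f\|_*^2$ if $f\in H^1$ is orthogonal to $Q$,
$\Lambda Q$, $xQ$, $i\Lambda Q$, $i\Lambda^2Q$ and $iQ'$.
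\item[F4] (\cite{Mer,MR2,MR3,MR4,Rap}) There is $\alpha^*>0$ with the following
properties. An $H^1$ solution with $M<M_0+\alpha^*$ that blows up at $T<\infty$
has the log-log rate or satisfies $\|\partial_xu\|_2\gtrsim(T-t)^{-1}$. As
$t\to T$ it converges in $L^2$ outside every neighborhood of one point. In this
range of masses, log-log data are open in $H^1$.
\end{enumerate}

Let $\mathcal G$ be the group of unitary operators
\[
(gv)(x)=\lambda^{-1/2}e^{i\gamma+i\phi(y)}v(y),\qquad
y=\frac{x-x_0}\lambda,\qquad\phi(y)=\xi y-\frac b4y^2 .
\]
Put $Q_a=Q+a\rho$. By \eqref{basis} and the implicit function theorem, every $u$
that is $L^2$-close to $\mathcal GQ$ has a unique decomposition
\begin{equation}\label{dec}
u=g(Q_a+\eps),\qquad\eps=P_c\eps,\qquad|a|+\|\eps\|_2\ll1 .
\end{equation}
The conditions on $\eps$ are pairings of $u$ with Schwartz functions. Hence
$(g,a)$ is smooth in $u$, and is $C^1$ in time along an $H^1$ solution. Set
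\[
r=g\eps,\qquad w=|\eps|_\loc,\qquad
\ta=a-\frac{\la B\eps,\eps\ra}{2e_0},\qquad ds=\frac{dt}{\lambda^2}.
\]
The function $u\mapsto\ta$ is $C^1$ on $H^1$. A symmetry of \eqref{NLS} acts at
each time by an element of $\mathcal G$. It therefore leaves $\eps$, $a$, $\ta$
and $ds$ unchanged.

Define
\begin{equation}\label{mdef}
\begin{gathered}
m_1=\frac{\lambda_s}\lambda+b,\qquad m_2=\frac{(x_0)_s}\lambda-2\xi,\qquad
m_3=\gamma_s-1-\xi^2-\xi m_2,\\
m_4=\xi_s+b\xi-m_1\xi+\tfrac b2m_2,\qquad\beta=b_s+b^2-2bm_1 .
\end{gathered}
\end{equation}
We write $\cO_3$ for a function of $(a,\eps)$ with two properties. First,
$|\cO_3|\les|a|(|a|+w)+w^3$. Second, on the set $\{|a|\le\sigma^2,\ w\le\sigma\}$
with $\sigma$ small, its increments are
$O(\sigma|\Delta a|+\sigma^2\|\Delta\eps\|_-)$. Throughout, $\Delta$ denotes a
difference.

\begin{lemma}[The modulation equations]\label{modul}
There are quadratic forms $q_1,\dots,q_6$, bounded for $\|\cdot\|_-$, such that
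along an $H^1$ solution with $|a|+w$ small,
\[
m_j=q_j(\eps)+\cO_3\ \ (j\le4),\quad\beta=\ta+q_5(\eps)+\cO_3,\quad
a_s=q_6(\eps)+\cO_3,\quad\ta_s=\cO_3 .
\]
In particular, $|m_j|+|\beta-a|+|\beta-\ta|+|a_s|\les a^2+w^2$.
\end{lemma}

\begin{proof}
Let $G=m_1\Lambda+m_2\partial_y-im_3-im_4y+\frac i4(\beta-a)y^2$. Substituting
\eqref{dec} in \eqref{NLS} and using $L_+\rho=y^2Q/4$ gives
\begin{equation}\label{epseq}
\begin{gathered}
\eps_s+a_s\rho=\cA\eps+G(Q_a+\eps)+i\mathcal R,\\
\mathcal R=F(Q_a+\eps)-F(Q)-F'(Q)(a\rho+\eps)+\tfrac a4y^2(a\rho+\eps).
\end{gathered}
\end{equation}
Give $\eps$ weight one and $a$ weight two. Then $\mathcal R$ is a polynomial
whose part of lowest weight is
\[
Q^3\big(10(\Re\eps)^2+2(\Im\eps)^2+4i\Re\eps\Im\eps\big).
\]
Apply $1-P_c$ to \eqref{epseq}. The terms $\eps_s$ and $\cA\eps$ disappear, and
$GQ-a_s\rho$ is an expansion in the basis \eqref{basis}. We get a linear system
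for $(m_1,\dots,m_4,\beta-a,a_s)$ whose matrix is an invertible constant plus a
linear function of $(a,\eps)$. Its right side consists of pairings of
$\mathcal R$ with Schwartz functions. This proves all the formulas but the last.

Pairing \eqref{epseq} with $Q$ gives $e_0a_s=-4\int Q^4\Re\eps\Im\eps+\cO_3$.
Since $B$ is localized, derivatives and weights in $G\eps$ can be moved onto
$B\eps$. Proposition \ref{Jprop} then gives
\[
\partial_s\la B\eps,\eps\ra=2\la B\eps,\cA\eps\ra+\cO_3
=-8\int Q^4\Re\eps\Im\eps+\cO_3 .
\]
The quadratic terms cancel in $\ta_s$.
\end{proof}

\subsection{The linearized equation}
Write $g=e^{i\gamma}g'$ and $[g']=|\lambda-1|+|x_0|+|b|+|\xi|$. Suppose that
$[g']$ is small. Then $\eta=e^{-i\gamma}r=g'\eps$ has $|\eta|_\loc\simeq w$ and
solves \eqref{lin} with $A=\partial_t\gamma-1$, $h=iF(\eta)$ and
\begin{equation}\label{fdef}
\begin{aligned}
f={}&i\big(F(g'Q_a+\eta)-F(g'Q_a)-F'(Q)\eta-F(\eta)\big)\\
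&+\lambda^{-2}g'\big(GQ_a-a_s\rho+i\mathcal R|_{\eps=0}\big).
\end{aligned}
\end{equation}
After expansion, each term of $f$ has an exponentially decaying factor. Also,
$(1-P_c)\eta=(1-P_c)(1-g'^{-1})\eta$. Lemma \ref{modul} therefore yields
\begin{equation}\label{fbound}
\begin{gathered}
\|f\|_++\|(1-\chi)h\|_2\les([g']+|a|+w)w+a^2,\\
|(1-P_c)\eta|_\loc\les[g']w,\qquad|A|\les[g']+a^2+w^2 .
\end{gathered}
\end{equation}

\subsection{The energy of the bubble}
Introduce
\[
p=\frac b\lambda,\quad\zeta=\frac\xi\lambda,\quad\alpha=\frac{\ta}{\lambda^2},
\quad\cE=p^2-\alpha,\quad d=\|\partial_xr\|_2+\frac w\lambda,\quad
\frac{d\tau}{dt}=\frac1\lambda .
\]
For $S$ we have $\lambda=|t|$, $p=\cE=1$ and $\zeta=\alpha=d=0$. By
\eqref{mdef},
\begin{equation}\label{odes}
\begin{gathered}
\lambda p_s=\beta+bm_1,\qquad\lambda\zeta_s=m_4-\tfrac b2m_2,\\
\cE_s=\frac{2p}\lambda(\beta-\ta+bm_1)-\frac{\ta_s}{\lambda^2}+2\alpha m_1 .
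\end{gathered}
\end{equation}
We work in the region
\begin{equation}\label{boot}
\lambda\le\lambda_*,\qquad-2\le p\le p_*,\qquad
|\cE-1|+d^2+\zeta^2\le\theta_*,\qquad|M(u)-M_0|\le\lambda_* .
\end{equation}
Here $p_*\geq2$ is the absolute constant of Lemma \ref{loglog}. We choose
$\theta_*$ small, and then $\lambda_*$ much smaller. In this region
\begin{equation}\label{basic}
|a|\les\lambda^2(|\alpha|+d^2)\les\lambda^2,\qquad
\|\eps\|_2^2\les|M(u)-M_0|+|a|,\qquad\|\eps\|_\infty^2\les\lambda d .
\end{equation}
The second bound comes from expanding $M(Q_a+\eps)$. It shows that \eqref{dec}
persists as long as \eqref{boot} holds.

\begin{lemma}\label{energy}
In the region \eqref{boot},
\begin{equation}\label{en}
d^2+\zeta^2\les|E(u)-e_0\cE|+\lambda|\alpha| .
\end{equation}
There is $\kappa>0$ such that, on any interval $I$ of $\tau$-length at most
$\kappa$ on which \eqref{boot} holds,
\begin{equation}\label{block}
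\int_I\big(|\cE_s|+|\zeta_s|+\lambda^{-2}|\ta_s|\big)\,ds
\les\sup_I\lambda^{1/4}(|\alpha|+d^2).
\end{equation}
\end{lemma}

\begin{proof}
Put $\tilde\eps=e^{i\phi}\eps$. Then $\|\tilde\eps\|_*=\lambda d$ and
$\lambda^2E(u)=E(e^{i\phi}Q_a+\tilde\eps)$. We have
\begin{gather*}
E(e^{i\phi}Q_a)=e_0(b^2-a)+\tfrac12M_0\xi^2+O(\lambda^2|a|),\\
E'(e^{i\phi}Q)=e^{i\phi}\big(-Q-2i\xi Q'+ib\Lambda Q+\phi'^2Q\big).
\end{gather*}
The last function is orthogonal to $\tilde\eps$, so the linear term in the
expansion is $O(|a|w)$. The terms of degree at least three are
$O(w^3+\|\eps\|_2^4\lambda^2d^2)$. Inserting or removing $e^{i\phi}$ in a
localized quadratic term costs $O(\lambda w^2)$. Using the definition of $\ta$,
we obtain
\[
E(u)=e_0\cE+\tfrac12M_0\zeta^2
+\frac{\la(L-1-B)\tilde\eps,\tilde\eps\ra}{2\lambda^2}
+O(\lambda|\alpha|+\lambda_*d^2).
\]
Since $(1-P_c)\tilde\eps$ is a Schwartz function of size $O(\lambda w)$,
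Proposition \ref{Jprop}.3 gives \eqref{en}.

Let $\lambda_I$ be the value of $\lambda$ at the start of $I$. On $I$, both
$\lambda$ and $x_0$ vary by $O(\kappa\lambda_I)$. Rescale by $\lambda_I$ and
translate. Then $[g']\les\kappa+\lambda_*$ on a time interval of length
$O(\lambda_I^{-1})$, on which $\|\eta\|_*\les\lambda_Id$ and
$\|\eta\|_\infty^4\les\lambda_I^2$. Odd reflection of each half-line and the free
$L^4_tL^\infty_x$ Strichartz estimate give
\[
\|Z\|_{L^4_t}\les\|\partial_x(\chi\eta)\|_{L^\infty_tL^2_x}
+\|\partial_x(\chi F(\eta))\|_{L^1_tL^2_x}\les\lambda_I\sup_Id .
\]
Hence $\|Z\|_{L^1_t}\les\lambda_I^{1/4}\sup_Id$. Integrate Theorem \ref{linear}
in time and use \eqref{fbound}. For small $\kappa$ and $\lambda_*$, the terms
containing $w$ are absorbed on the left. Together with \eqref{basic}, this gives
\[
\int_I(w+|a|)\,ds\les\lambda_I^{1/4}\sup_I(d+|\alpha|).
\]
By \eqref{odes} and Lemma \ref{modul}, the integrand in \eqref{block} is
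$O\big((d+|\alpha|)(w+|a|)\big)$. This proves \eqref{block}.
\end{proof}

\subsection{A criterion for log-log blow-up}
The next lemma is a form of Rapha\"el's criterion \cite{Rap}. Our parameters
differ from his, so we include the proof, which is the virial computation of
\cite{MR1}.

\begin{lemma}\label{loglog}
There is an absolute constant $p_*\geq2$ such that the following holds for small
$\lambda_*$. If $|E(u)|\le2e_0$, $|\mathcal P(u)|\le1$, and at some time
\eqref{boot} holds with $p=p_*$, then $u$ blows up at the log-log rate.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. From the given time on, use the decomposition
\[
u=\mu^{-1/2}e^{i\vartheta}v\Big(\frac{x-x_1}\mu\Big),\qquad v=Q+f,\qquad
f\perp\Lambda Q,\ yQ,\ i\Lambda^2Q .
\]
By F2 it exists, with $\|f\|_{H^1}\le\delta$, while $\mu\le4\lambda_*$. Write
$f=f_R+if_I$, and let a dot denote $\mu^2\partial_t$. Then
\[
\dot v=i\big(\partial_y^2v-v+F(v)\big)+n_1\Lambda v+n_2\partial_yv-in_3v,
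\qquad n_1=\dot\mu/\mu,\quad|n_j|\les\|f\|_* .
\]
Expand $E(v)=\mu^2E(u)$ and $\mathcal P(v)=\mu\mathcal P(u)$, and differentiate
$\la f,yQ\ra=0$. This gives
\begin{equation}\label{almost}
|\la f_R,Q\ra|+|\la f_I,Q'\ra|+|n_2|\les\mu+\delta\|f\|_* .
\end{equation}
Let $c=\la f_I,\Lambda Q\ra/(2e_0)$. Scaling gives
$\la E'(v),\Lambda Q\ra=2E(v)-\la E'(v),\Lambda f\ra$. Integration by parts
shows that the last pairing is $H(f)+O(\delta\|f\|_*^2)$. The resulting formula
extends from Schwartz functions to $H^1$. Thus
\begin{equation}\label{vir}
2e_0\dot c=H(f)-2E(v)-n_2\la f_I,\partial_y\Lambda Q\ra+O(\delta\|f\|_*^2).
\end{equation}

Let $Y$ be $y^2Q$ plus the multiple of $Q$ that makes $\la Y,\Lambda^2Q\ra=0$.
Put $f^\perp=f+icY/4$, so that $f^\perp\perp i\Lambda Q,\,i\Lambda^2Q$. On
imaginary parts, $H$ is the form of $\frac12[L_-,\Lambda]$, and
\[
\tfrac12[L_-,\Lambda]Y=\tfrac12L_-\Lambda Y+2\Lambda^2Q .
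\]
Hence $H(iY)=0$ and $H(f^\perp)=H(f)+\frac c4\la L_-f_I,\Lambda Y\ra$. The
equation for $v$ also gives
\[
\la\dot f_R,\Lambda Y\ra=\la L_-f_I,\Lambda Y\ra+O(\|f\|_*^2),\qquad
\la\dot f_R,Y\ra=-8e_0(c+n_1)+O(\|f\|_*^2).
\]
Set $\tilde c=c\big(1+\la f_R,\Lambda Y\ra/(8e_0)\big)$. By parity, we may
replace $f$ by $f^\perp$ in the $n_2$ term of \eqref{vir}. By \eqref{almost} and
F3, there is $c_0>0$ such that
\[
\dot{\tilde c}\ge c_0\|f^\perp\|_*^2-C\delta\tilde c^2-C\mu^2 .
\]
For a large absolute $C_1$, the quantity
$\tilde\mu=\mu\exp\big(\la f_R,Y\ra/(8e_0)-C_1\tilde c\big)=\mu(1+O(\delta))$
then satisfies
\[
\dot{\tilde\mu}/\tilde\mu\le-\tilde c+C\tilde c^2+C\mu^2 .
\]

Consequently there is an absolute $C_2\geq1$ such that
$\tilde c\ge C_2\tilde\mu$ implies $\dot{\tilde\mu}/\tilde\mu\le-\tilde c/2$ and
$\dot{\tilde c}/\tilde c\ge-\tilde c/4$. Then $\tilde\mu$ decreases and
$\tilde c\,\tilde\mu^{-1/2}$ does not decrease, so the condition persists. It
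follows that $\partial_t(\tilde\mu^{3/2})$ is bounded above by a negative
constant. Thus $u$ blows up at a finite time $T$, with
$\|\partial_xu\|_2\les(T-t)^{-2/3}$. By F4 the rate is log-log.

At the given time, $|e^{i\phi}(Q_a+\eps)-Q|_\loc=O(\lambda)$ and
$\la e^{i\phi}(Q_a+\eps),i\Lambda Q\ra=2e_0b+O(\lambda^2)$. Passing to the new
decomposition changes the parameters by relative amounts $O(\lambda)$, in the
directions $\Lambda Q$, $Q'$, $iQ$. These are orthogonal to $i\Lambda Q$. Hence
$\tilde c/\tilde\mu=p_*(1+O(\delta))+O(\lambda)$, and $p_*=2C_2$ suffices.
\end{proof}

\subsection{The three regimes}\label{three}
Let $\lambda_0\ll\lambda_*$. Choose $\cU$ so small that every solution with
$u(-1)\in\cU$ reaches the time $-\lambda_0$, and there satisfies
$\lambda_0/2\le\lambda\le2\lambda_0$ and
\[
|p-1|+|\alpha|+d+|\zeta|+|E-e_0|+|M-M_0|+|\mathcal P|\le\lambda_0 .
\]
We normalize $s=1/\lambda_0$ at that time.

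\begin{proposition}[Trichotomy]\label{tri}
For small $\lambda_0$, every such solution scatters, blows up at the log-log
rate, or satisfies \eqref{boot} up to a finite blow-up time $T$. In the last
case there are $p_\infty\in[\frac12,\frac32]$, $|\zeta_\infty|\le1$ and $x_T$
such that
\begin{equation}\label{asym}
|p-p_\infty|+|\zeta-\zeta_\infty|+\Big|\frac\lambda{T-t}-p_\infty\Big|
+\Big|\frac{x_0-x_T}{T-t}+2\zeta_\infty\Big|\les(T-t)^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
Consider the maximal interval starting at $-\lambda_0$ on which \eqref{boot}
holds. On it, \eqref{odes} and Lemma \ref{modul} give
\begin{equation}\label{riccati}
\frac{d\log\lambda}{d\tau}=-p+O(\lambda),\qquad
\frac{dp}{d\tau}=p^2-1+O\big(|\cE-1|+d^2+\lambda|\alpha|\big).
\end{equation}
Both errors are $O(\theta_*)$. If $p$ reaches $3/2$, it increases from then on
at rate at least $1$. If $p$ reaches $1/2$, it decreases to $-1/2$ within a
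bounded $\tau$-interval, and afterwards stays in $[-\frac32,-\frac12]$.

Outside one bounded $\tau$-interval, $\lambda$ therefore decreases exponentially
and then possibly increases exponentially. Summing \eqref{block} over
consecutive intervals and using \eqref{en}, we find
\begin{equation}\label{improve}
(|\cE-1|+d^2+\zeta^2)(t)\les\max_{[-\lambda_0,t]}\lambda^{1/4}.
\end{equation}
This improves the third condition in \eqref{boot}. Since
$\|\partial_xu\|_2\simeq1/\lambda$, the solution cannot end at finite $\tau$.
Three cases remain.

\emph{Case 1: $p$ reaches $p_*$.} Lemma \ref{loglog} applies.

\emph{Case 2: $p$ reaches $1/2$.} Then $\lambda$ eventually increases to
$\lambda_*$. On its way up to $\lambda_0^{1/2}$, the solution spends a
$\tau$-interval of length $\gtrsim|\log\lambda_0|$ with $p\le-1/2$. By
\eqref{riccati} and \eqref{improve}, $|p+1|+|\cE-1|=o(1)$ when
$\lambda=\lambda_0^{1/2}$. Here $o(1)\to0$ as $\lambda_0\to0$, uniformly in the
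data.

Let $\Theta$ and $\Xi$ be the suprema of $|\cE-1|+d^2+\zeta^2$ and of $|\alpha|$
from that time until $\lambda=\lambda_*$. Lemma \ref{energy} gives
\[
\Theta\les o(1)+\lambda_*^{1/4}(\Theta+\Xi).
\]
The equilibrium $p=-1$ of \eqref{riccati} is attracting, and $\alpha=p^2-\cE$.
Therefore
\[
\sup|p+1|+\Xi\les o(1)+\Theta+\lambda_*\Xi .
\]
All these quantities are thus $o(1)$, and so is $\|\eps\|_2$ by \eqref{basic}.
When $\lambda=\lambda_*$, the solution is $o(1)$-close in $L^2$ to
$\overline{S(-\lambda_*)}$, up to translation and phase. The solution
$\overline{S(-t)}$, $t\ge\lambda_*$, scatters. By F1, so does $u$ if $\lambda_0$
is small.

\emph{Case 3: $p$ stays in $(\frac12,\frac32)$.} Then $\lambda$ decays
exponentially in $\tau$, so $T<\infty$ and $\lambda\simeq T-t\simeq1/s$. Sum
\eqref{block} up to $T$. We see that $\cE$ and $\zeta$ converge with error
$O(\lambda^{1/4})$. Since $\ta\to0$, we also get $|\ta|\les\lambda^{9/4}$. Hence
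$p=(\cE+\alpha)^{1/2}$ converges with error $O(\lambda^{1/4})$. Integrating
$\partial_t\lambda=-p+O(\lambda)$ and $\partial_tx_0=2\zeta+O(\lambda)$ gives
\eqref{asym}.
\end{proof}

Let $\cL$, $\cS$, $\cN$ be the sets of data in Cases 1, 2, 3, respectively. The
first two are open by F4 and F1. In Case 3, \eqref{asym} gives \eqref{pcrate},
and shows that $gQ_a-e^{i\vartheta(t)}\tilde S(t)\to0$ in $L^2$ for suitable
$\vartheta$ and $\tilde S$. The remainder $r$ is bounded in
$H^1\subset L^\infty$. By F4 it converges in $L^2$ away from the singular point,
hence in $L^2(\R)$, to some $u^*\in H^1$. This proves statements 1--3 of Theorem
\ref{main}.

\subsection{Decay of the radiation on $\cN$}
Take a solution with data in $\cN$. By scaling, translations and a boost,
arrange that $T=x_T=\zeta_\infty=0$ and $p_\infty=1$. Then apply \eqref{pc}. We
call the result the \emph{soliton frame} of this solution, and keep the same
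letters in it.

The map \eqref{pc} changes $(\lambda,x_0,b,\xi)$ into
$(t\lambda,\,tx_0,\,b-t\lambda^2,\,\xi+t\lambda x_0/2)$, where $t$ is the new
time. It turns $2i\partial_x$ into $\Gamma=x+2it\partial_x$. By \eqref{asym} and
\eqref{basic}, for $t\ge t_0\simeq1/\lambda_0$ we have $s\simeq t$ and
\begin{equation}\label{apriori}
\begin{gathered}
[g']\les t^{-1/4},\qquad|a|\les t^{-2},\qquad\|r\|_2+\|\Gamma r\|_2\les1,\\
w+\|\eps\|_\infty^2+\|\la y\ra^{-1}\partial_y\eps\|_2\les t^{-1}.
\end{gathered}
\end{equation}
These constants do not depend on $\lambda_0$. We fix $\lambda_0$ small enough
for the absorption in the next proof.

\begin{proposition}[Decay]\label{decay}
If $u_0\in\cN\cap X$, there is $R$, locally bounded in terms of $u_0\in X$, such
that
\begin{equation}\label{star}
w\le Rs^{-3/2},\qquad|\ta|\le Rs^{-7/2},\qquad
\|\eps\|_\infty^2+\|\la y\ra^{-1}\partial_y\eps\|_2\le Rs^{-1}.
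\end{equation}
In the soliton frame, with constants depending on $R$,
\begin{equation}\label{param}
|a|+|\beta|+|m_j|+|a_s|\les t^{-3},\qquad|b|+|\xi|\les t^{-2},\qquad
[g']+|A|\les t^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
We apply Theorem \ref{linear} in the soliton frame. The odd extension of
$e^{i\gamma}z$ from either half-line solves the free equation. Write it as
$z^0+z^1$, where $z^0$ carries the data $\chi r(t_0)$ and $z^1$ the source
$i\chi F(r)$.

Put $\sigma=t-t_0$. The dispersive estimate and the identity
$(x+2i\sigma\partial_x)e^{i\sigma\partial_x^2}=e^{i\sigma\partial_x^2}x$ give
\[
\|\la x\ra^{-1}\partial_xz^0(t)\|_\infty\les\sigma^{-3/2}\|\la x\ra r(t_0)\|_1 .
\]
For $\sigma\le1$ we use the $H^2$ bound instead.

Since $|\Gamma F(r)|\les|r|^4|\Gamma r|$, \eqref{apriori} implies
\[
\|\chi F(r)\|_1+\|\Gamma(\chi F(r))\|_1
\les\|r\|_\infty^3\|r\|_2(\|r\|_2+\|\Gamma r\|_2)+t\|r\|_\infty^5\les t^{-3/2}.
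\]
The operator $\Gamma$ commutes with the free equation, so
$\|z^1\|_\infty+\|\Gamma z^1\|_\infty\les t^{-1/2}$. Writing
$2it\partial_x=\Gamma-x$, we conclude that $Z(t)\le R_0t^{-3/2}$, with $R_0$
locally bounded in terms of $u_0$.

Theorem \ref{linear}, \eqref{fbound} and \eqref{apriori} now give, after
increasing $R_0$,
\[
w(t)\le R_0t^{-3/2}+C\lambda_0^{1/4}\int_{t_0}^tk(t-t')w(t')\,dt' .
\]
For $t\le t_0+1$ this follows directly from \eqref{apriori}. Since
$\int_1^tk(t-t')t'^{-3/2}\,dt'\les t^{-3/2}$, absorption on compact intervals
gives $w\le2R_0t^{-3/2}$.

We know that $\ta\to0$ and $|a-\ta|\les t^{-3}$. Integrate $\ta_s=\cO_3$ from
infinity, starting with $|a|\les t^{-2}$. This successively gives the bounds
$t^{-5/2}$, $t^{-3}$ and $t^{-7/2}$ for $\ta$, proving \eqref{star}. Lemma
\ref{modul} gives the first part of \eqref{param}. The rest follows by
integrating \eqref{odes} and \eqref{mdef} from infinity, where $[g']\to0$.
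\end{proof}

We shall need to know that a slowly varying rotation generated by $\cJ$ has
little effect on time integrals of quadratic forms.

\begin{lemma}\label{osc}
In the setting of Proposition \ref{decay}, let $\omega=P_c\eta$. Let $q$ be a
symmetric bilinear form bounded for $\|\cdot\|_-$. Then, for $t'\ge2t_0$,
\[
\Big|\int_{t'}^\infty q(\omega,\cJ\omega)\,dt\Big|\les_R t'^{-5/2}.
\]
\end{lemma}

\begin{proof}
Since $-i=\cJ-K$, equation \eqref{lin} gives
\[
\partial_t\omega=(\cA+A\cJ)\omega+P_c\big(f-AK\eta+iF(\eta)\big).
\]
The last term is $O(t^{-2})$ in $L^2$. We also have $A=O(1/t)$ and
$\|\omega\|_-\les t^{-3/2}$, and the propagator is bounded on $L^2$ by
\eqref{U} below. Hence
\[
\|\omega(t+\sigma)-e^{\sigma\cA}\omega(t)\|_-\les|\sigma|t^{-2}
\qquad(|\sigma|\le t/2).
\]
For $t\in[t',2t']$, Proposition \ref{Jprop}.4 then gives
\[
q(\omega,\cJ\omega)(t)=\int_{0+}^{t'/2}\frac{\varpi(\sigma)}\sigma
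\big[q(\omega(t),\omega(t+\sigma))-q(\omega(t-\sigma),\omega(t))\big]\,d\sigma
+O(t^{-7/2}).
\]
The two terms in brackets are translates of one another. Their difference,
integrated over $[t',2t']$, is therefore $O(\sigma t'^{-3})$. The truncated
principal values are uniformly bounded on $H^1$, which justifies interchanging
the integrals. Thus the integral over $[t',2t']$ is $O(t'^{-5/2})$. Now sum over
dyadic intervals.
\end{proof}

\subsection{Comparison of two solutions}
Subscripts now label two solutions, and $\Delta$ is the second minus the first
at the same time $t$.

\begin{proposition}[Comparison]\label{comp}
For each $R$ there are positive constants $t_R,c_R,C_R$ with the following
property. Let $u_1$ have data in $\cN\cap X$ and satisfy \eqref{star}. Let $u_2$
have data in $\cU\cap X$. Write both in the soliton frame of $u_1$, and suppose
that
\[
t_R\le t_1\le t_2,\qquad\delta:=\|\Delta u(t_1)\|_{H^1}\le c_Rt_2^{-3},\qquad
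\tfrac12\le s_2(t_1)/s_1(t_1)\le2 .
\]
Suppose also that $u_2$ satisfies \eqref{dec} and \eqref{star} on $[t_1,t_2]$
for as long as it exists. Then it exists on $[t_1,t_2]$, $s_2\simeq t$ there,
and
\begin{equation}\label{cauchy}
|\Delta\ta(t_2)-\Delta\ta(t)|\le C_Rt^{-1/2}\delta\qquad(t_1\le t\le t_2).
\end{equation}
If $u_2$ also has data in $\cN$ and satisfies \eqref{star} for all $s$, then
\begin{equation}\label{cone}
|\Delta\ta(t)|\le C_Rt^{-1/2}\delta\qquad
\big(t_1\le t\le(c_R/\delta)^{1/3}\big).
\end{equation}
\end{proposition}

\begin{proof}
Constants may depend on $R$, but not on $t_1$ or $t_2$. Set
\[
D(t)=\delta+\sup_{t_1\le t'\le t}\Big(|\Delta\ta|
+\frac{|\Delta b|+|\Delta\xi|}{t'}
+\frac{|\Delta\lambda|+|\Delta x_0|}{t'^2}+\frac{|\Delta\gamma|}{t'^3}\Big)(t').
\]
With nearby lifts of the phases, $D(t_1)\les\delta$. Work on a maximal
subinterval where $t^3D\le\kappa_1$, with $\kappa_1$ small. There $s_2\simeq t$,
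and both solutions satisfy \eqref{param}. They are bounded in $L^\infty$, so
$u_2$ cannot blow up on this interval.

\emph{Step 1: the radiation.} For either solution put $\theta=\gamma-t$ and
$\psi=e^{-\theta\cJ}P_c\eta$. We have
\[
e^{-\theta\cJ}P_c=e^{i\theta}+K_\theta,\qquad
K_\theta=-\cos\theta\,(1-P_c)-\sin\theta\,K,
\]
and $K_\theta$ is localized. Therefore
\begin{equation}\label{psi}
\begin{gathered}
\psi=e^{-it}r+K_\theta\eta,\qquad
\partial_t\psi=\cA\psi+P_c\big(\tilde f+iF(e^{-it}r)\big),\\
\tilde f=e^{-\theta\cJ}P_c(f-AK\eta)+K_\theta\,iF(\eta).
\end{gathered}
\end{equation}
Let
\[
\mu(t)=\sup_{[t_1,t]}t'^{-1/2}|\Delta\psi(t')|_\loc,\qquad
\nu(t)=\sup_{[t_1,t]}t'^{-3/2}\|\Delta\psi(t')\|_2 .
\]
The coefficients of $(1-P_c)\eta$ have the form $\la\eta,\varphi-g'\varphi\ra$
with $\varphi$ Schwartz. From $\eta=e^{\theta\cJ}\psi+(1-P_c)\eta$ we get
\begin{equation}\label{deta}
\Delta\eta=(e^{\Delta\gamma\cJ}-1)P_c\eta_1+e^{\theta_2\cJ}\Delta\psi
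+O_\loc\big(t^{-1}|\Delta\eta|_\loc+t^{1/2}D\big).
\end{equation}
For large $t_R$, this gives $|\Delta\eta|_\loc\les t^{3/2}D+t^{1/2}\mu$.

Near the identity, $g'\mapsto g'^{-1}\varphi$ is Lipschitz into $\|\cdot\|_-$,
with constant $O(\|\la x\ra^{-3}\varphi\|_{H^1})$. By \eqref{star}, this
constant is $O(1/t)$ for $\varphi=\eta_1$ and for $\varphi=\cJ\eta_1$. Thus
$\|\Delta\eps\|_-\les|\Delta\eta|_\loc+tD$. Lemma \ref{modul} and \eqref{mdef}
then give
\begin{gather*}
|\Delta a|+|\Delta\beta|+|\Delta m_j|+|\Delta a_s|
\les D+t^{-3/2}|\Delta\eta|_\loc,\\
|\Delta A|\les t^2D+t^{-3/2}|\Delta\eta|_\loc .
\end{gather*}
Now use \eqref{fdef}, \eqref{psi} and $\|f-AK\eta\|_+\les t^{-5/2}$. We obtain
\begin{gather*}
\|\Delta\tilde f\|_+\les t^{-5/2}|\Delta\gamma|+t^{-1}|\Delta\eta|_\loc
+t^{1/2}D\les t^{1/2}(D+\mu/t_1),\\
\|\Delta r\|_2\les t^{3/2}(D+\nu+\mu/t_1).
\end{gather*}
Moreover,
\[
\|\Delta F(r)\|_2\les t^{-2}\|\Delta r\|_2,\quad
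\|\Delta F(r)\|_1\les t^{-3/2}\|\Delta r\|_2,\quad
\|\Delta\psi(t_1)\|_{H^1}\les\delta .
\]

Apply Duhamel's formula to \eqref{psi}, with Proposition \ref{known} below. For
$\nu$ we use the $L^2$ bound. For $\mu$ we use the $H^1$ bound on the data, the
kernel $k$ on $\Delta\tilde f$, and the $L^1\to L^\infty$ bound on
$\Delta F(r)$. The result is
\[
\nu\les D+(\mu+\nu)/t_1,\qquad\mu\les D+\nu+\mu/t_1 .
\]
For large $t_R$ we conclude that $\mu+\nu\les D$.

Put $\omega=P_c\eta_1$. Returning to \eqref{deta}, and using the Lipschitz bound
for $g'^{-1}$ again, we find
\begin{equation}\label{deps}
\eps_1=\omega+O_-(t^{-2}),\qquad
\Delta\eps=\Delta\gamma\,\cJ\omega+O_-(tD+t^{9/2}D^2).
\end{equation}
In particular, $\|\Delta\eps\|_-\les t^{3/2}D$ and
$|\Delta a|+|\Delta m_j|\les D$.

\emph{Step 2: the parameters.} Every $\cO_3$ term has size $O(t^{-9/2})$ and
difference $O(t^{-3/2}D)$. Since $\partial_t=\lambda^{-2}\partial_s$,
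\begin{equation}\label{dta}
|\partial_t\Delta\ta|\les t^{-3/2}D .
\end{equation}
Let $q_j$ also denote the associated symmetric bilinear forms. By \eqref{mdef},
\eqref{param} and \eqref{deps},
\begin{align*}
\partial_t\Delta b&=\Delta\ta+2\Delta\gamma\,q_5(\omega,\cJ\omega)
+O\big((t^{-1/2}+t^3D)D\big),\\
\partial_t\Delta\xi&=2\Delta\gamma\,q_4(\omega,\cJ\omega)
+O\big((t^{-1/2}+t^3D)D\big),
\end{align*}
and
\[
|\partial_t\Delta\lambda|+|\partial_t\Delta x_0|\les|\Delta b|+|\Delta\xi|+D,
\qquad|\partial_t\Delta\gamma|\les|\Delta\lambda|+D .
\]
Integration by parts and Lemma \ref{osc} give
\[
\Big|\int_{t_1}^t\Delta\gamma\,q_j(\omega,\cJ\omega)\,dt'\Big|\les t^{1/2}D(t).
\]
Integrate the equations for $\ta$, then $(b,\xi)$, then $(\lambda,x_0)$, and
finally $\gamma$. This yields
\[
D\les\delta+(t_1^{-1/2}+\kappa_1)D .
\]
Choose $\kappa_1$ small and $t_R$ large, so that $D\les\delta$. For small $c_R$
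the condition $t^3D\le\kappa_1$ is then strictly improved on $[t_1,t_2]$. Now
\eqref{cauchy} follows from \eqref{dta}.

For \eqref{cone}, take $t_2=(c_R/\delta)^{1/3}$. By \eqref{star},
$|\Delta\ta(t_2)|\les t_2^{-7/2}\les t_2^{-1/2}\delta$.
\end{proof}

\subsection{The threshold manifold}
\begin{proof}[Proof of Theorem \ref{main}, statement 4]
The set $\cN$ is closed in $\cU$, and $X$ is dense in $H^1$. It suffices to show
that $\cN\cap X$ has empty interior in $X$.

Suppose that the data of $u_1$ are an interior point. Choose $R$ valid in a
neighborhood of them. In the soliton frame of $u_1$, fix a large $t_1$ and set
\[
u_2(t_1)=u_1(t_1)+h\,g_1(t_1)\rho,\qquad h\in\R .
\]
This leaves $g$ and $\eps$ unchanged at time $t_1$, so $\Delta\ta(t_1)=h$, while
$\delta\les|h|$ uniformly in $t_1$. By F1, the data of $u_2$ tend to those of
$u_1$ in $X$ as $h\to0$. For small $h\neq0$, \eqref{cone} then gives
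$|h|\les_Rt_1^{-1/2}|h|$. This is false for large $t_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, statement 5]
Times now refer to the original frame. Take $R$ to be twice a constant for which
\eqref{star} holds for all data in $\cN$ near $S(-1)$ in $X$. Fix $t^\circ<0$
close to $0$, and write $S(t^\circ)=g^\circ Q$. By F1,
\[
\Phi(u_0)=(g^\circ)^{-1}u(t^\circ)
\]
is a smooth diffeomorphism between neighborhoods of $S(-1)$ and $Q$ in $X$. We
shrink these neighborhoods after choosing $t^\circ$.

Let $f_1,f_2\in\Phi(\cN)$. In the soliton frame of the first solution, $t^\circ$
becomes a time $t_1\simeq|t^\circ|^{-1}$. The two solutions at that time are
$gf_1$ and $gf_2$, with $g$ in a fixed compact subset of $\mathcal G$. Hence
$\delta\les\|f_2-f_1\|_X$, and \eqref{cone} gives
\[
|\ta(f_2)-\ta(f_1)|\le C|t^\circ|^{1/2}\|f_2-f_1\|_X,
\]
with $C$ independent of $t^\circ$. The differential of $\ta$ at $Q$ is
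$e_0^{-1}\la\cdot,Q\ra$. For small $|t^\circ|$, the set $\Phi(\cN)$ is therefore
a Lipschitz graph in the direction $Q$ over a subset of $Q^\perp$.

Fix a small $h_0>0$. The solution corresponding to $(1-h_0)Q$ has mass below
$M_0$, so its data lie in $\cS$. The solution corresponding to $(1+h_0)Q$ blows
up, because its image under \eqref{pc} has negative energy. Its data are not in
$\cN$, by the graph property and $Q\in\Phi(\cN)$. So they lie in $\cL$.

By openness, for all small $f\in X\cap Q^\perp$ the segment
$\{f+(1+h)Q:|h|\le h_0\}$ joins $\Phi(\cS)$ to $\Phi(\cL)$. By connectedness it
meets $\Phi(\cN)$, and it does so at a single point $h=h(f)$. Again by
connectedness, the part below this point lies in $\Phi(\cS)$ and the part above
it in $\Phi(\cL)$.

It remains to prove that $h$ is $C^1$. Fix $f_1\in\Phi(\cN)$, with blow-up time
$T_1$. For $t^\circ\le t<T_1$, let $\mathcal F_t(f)$ be the value of $\ta$ at
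time $t$ for the solution corresponding to $f$. This function is $C^1$ near
$f_1$. Put $\ell_t=D\mathcal F_t(f_1)$.

On a fixed compact time interval, all sufficiently close solutions satisfy
\eqref{star}, by our choice of $R$. Letting $\delta\to0$ in \eqref{cauchy} gives
\[
\|\ell_{t'}-\ell_t\|_{X^*}\le C(T_1-t)^{1/2}\qquad(t<t'<T_1).
\]
So $\ell_t$ converges to a functional $\ell$. It is close to
$e_0^{-1}\la\cdot,Q\ra$, and in particular $\ell(Q)\ne0$.

Now fix $t$, and let $f_2,f_3\in\Phi(\cN)$ tend to $f_1$. Applying \eqref{cone}
to this pair gives
\[
|\mathcal F_t(f_3)-\mathcal F_t(f_2)|\le C(T_1-t)^{1/2}\|f_3-f_2\|_X .
\]
We use the differentiability of $\mathcal F_t$ and then let $t\to T_1$. This
shows that $\ell(f_3-f_2)=o(\|f_3-f_2\|_X)$. Thus $h$ is strictly differentiable
at every point, with differential $-\ell/\ell(Q)$, and hence is $C^1$.
\end{proof}

\subsection{The flow near the ground state}
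\begin{proof}[Proof of Corollary \ref{cor}]
Call the solution $U$, and normalize so that $U(1)$ is close to $e^iQ$ in
$\Sigma$. It is the image under \eqref{pc} of the solution $u$ with
$u(-1)=e^{-ix^2/4}U(1)\in\cU$, and
\[
\|U(t)\|_6^6=t^{-2}\|u(-1/t)\|_6^6 .
\]
Let $T\le\infty$ be the forward endpoint of the lifespan of $u$. If $T>0$, this
identity gives (a). If $T<0$, the identity and conservation of energy transfer
the blow-up rate, giving (b) or (c). If $T=0$ and $u(-1)\in\cL$, it gives (e).

Suppose that $T=0$ and $u(-1)\in\cN$. Then \eqref{pc} takes $\tilde S$ to a
soliton. It takes $u^*$ to $t^{-1/2}e^{ix^2/(4t)}u^*(x/t)$, which is a free wave
up to $o_{L^2}(1)$. This is (d).

Cases (a) and (b) are open by F1 and F4. We showed that $\cN\cap X$ has empty
interior in $X$, so the data in cases (c) and (d) are nowhere dense in $\Sigma$.
In case (e), multiply the data by $e^{icx^2}$ with small $c>0$. By
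pseudo-conformal symmetry, the new forward evolution is the image of a compact
time interval of the old one, so it scatters. This proves density.
\end{proof}

\section{Linear estimates}\label{linsec}

\subsection{Notations and basic results}
We take the following statement from the literature. Part 1 is due to Weinstein
\cite{W2}. For parts 2 and 3 see \cite[Section 2]{KS2}, which rests on the
spectral analysis of \cite{Per} and the linear theory of \cite{KS1}. Those
papers write $\cA$ as a matrix operator acting on $(f,\bar f)$.

\begin{proposition}\label{known}
\begin{enumerate}
\item[1.] $\la Lf,f\ra\simeq\|f\|_{H^1}^2$ on $H^1_c=H^1\cap\Ran P_c$. In
particular, $e^{t\cA}P_c$ is uniformly bounded on $H^1$.
\item[2.] The spectrum of the complexification of $\cA$ on $\Ran P_c$ is
$\{i\sigma:\sigma\in\R,\ |\sigma|\ge1\}$, and it contains no eigenvalue.
\item[3.] $e^{t\cA}P_c$ is uniformly bounded on $L^2$, and for $j=0,1$,
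\[
\|\la x\ra^{-j}e^{t\cA}P_cf\|_\infty\les|t|^{-1/2-j}\|\la x\ra^jf\|_1 .
\]
\end{enumerate}
\end{proposition}

Write $\cA=\cA_0+V$, where $\cA_0=-i(1-\partial_x^2)$ and
$Vf=iQ^4(3f+2\bar f)$.

\subsection{The complex structure}
\begin{proof}[Proof of Proposition \ref{Jprop}]
Equip $H^1_c$ with the inner product $\la Lf,g\ra$. The group $e^{t\cA}$ is
orthogonal, so $\cA$ is skew-adjoint. Let $\cA=\cJ\Omega$ be its polar
decomposition. By Proposition \ref{known}, $\Omega\ge1$ and $\Omega$ has no
eigenvalues. Extend $\cJ$ by zero on the generalized kernel.

Choose $\varpi$ even and Schwartz, with $\varpi(0)=1/\pi$ and with Fourier
transform supported in $(-1,1)$. Then
\[
\mathrm{p.v.}\int\sigma^{-1}\varpi(\sigma)e^{i\sigma\nu}\,d\sigma
=i\operatorname{sgn}\nu\qquad(|\nu|\ge1),
\]
and the truncated integrals are uniformly bounded. The spectral theorem gives
part 4.

For real $\mu$, let $R=(\mu-\cA)^{-1}P_c$ and $R_0=(\mu-\cA_0)^{-1}$. The
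spectral gap and the boundedness of the group make $R$ uniformly bounded on
$L^2$. With symmetric limits of integration, $\int R\,d\mu=\pi\cJ$ and
$\int R_0\,d\mu=-\pi i$. The resolvent identities give
$R=R_0P_c+R_0V(P_c+RV)R_0$. Hence
\[
K=i(1-P_c)+\frac1\pi\int_\R R_0V(P_c+RV)R_0\,d\mu .
\]
The kernel of $R_0$ is $-ie^{-\varkappa|x-y|}/(2\varkappa)$, where
$\varkappa=\sqrt{1-i\mu}$ and $\Re\varkappa\simeq\la\mu\ra^{1/2}$. On any
polynomially weighted $L^2$ space, $R_0$ therefore has norm $O(\la\mu\ra^{-1})$
and $\partial_xR_0$ has norm $O(\la\mu\ra^{-1/2})$. The middle factor maps
$\la x\ra^nL^2$ to $\la x\ra^{-n}L^2$ uniformly in $\mu$. So the integral
converges absolutely as a localized operator. This proves part 1.

Since $i\cA=L$, on $H^1_c$ we have
\[
\mathfrak n(f,g):=\la i\cJ f,g\ra=\la L\Omega^{-1}f,g\ra .
\]
This form is symmetric and positive, and $\mathfrak n(f,\cA f)=0$. It is the
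quasi-particle number of the linearized flow. On $H^1$ it depends only on $P_cf$
and $P_cg$. Since $B=i\cJ-1$, the operator $B$ is symmetric and
\[
\la Bf,\cA f\ra=-\la f,\cA f\ra=-4\int Q^4\Re f\Im f
\]
for Schwartz $f$. Part 2 follows by density.

For part 3, let $W=\Omega-1\ge0$. On $H^1_c$ we have
$\la(L-1-B)f,f\ra=\mathfrak n(Wf,f)$. Take $g\in C_c^\infty$ and $\mu>0$. By the
spectral theorem, Proposition \ref{known} and part 1,
\[
\mathfrak n\Big(\frac W{W^2+\mu^2}P_cg,P_cg\Big)
=\int_0^\infty e^{-\mu t}\la ie^{-t\cJ}e^{t\cA}P_cg,g\ra\,dt
\les\|k\|_1\|\la x\ra g\|_1^2 .
\]
Apply Cauchy--Schwarz to $\mathfrak n\big(f,W^2(W^2+\mu^2)^{-1}P_cg\big)$ and
let $\mu\to0$. Since $W$ is injective, this gives
\[
|\la i\cJ f,g\ra|\les\mathfrak n(Wf,f)^{1/2}\|\la x\ra g\|_1 .
\]
Thus $|f|_\loc^2\les|\cJ f|_\loc^2\les\mathfrak n(Wf,f)$. Finally,
$\|\partial_xf\|_2^2\le\mathfrak n(Wf,f)+C|f|_\loc^2$.
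\end{proof}

\subsection{Estimates with a time-dependent frequency}
For any real, locally integrable $A$, the propagator of $\cA+A(t)\cJ$ on
$\Ran P_c$ is
\[
U(t,t')=(\cos\vartheta+\cJ\sin\vartheta)\,e^{(t-t')\cA}P_c,\qquad
\vartheta=\int_{t'}^tA .
\]
By Propositions \ref{Jprop} and \ref{known}, it satisfies
\begin{equation}\label{U}
\|U(t,t')f\|_2\les\|f\|_2,\qquad|U(t,t')f|_\loc\les k(t-t')\|f\|_+,
\end{equation}
with constants independent of $A$.

\begin{proof}[Proof of Theorem \ref{linear}]
Let $\chi_1$ be smooth, zero near the origin, and equal to $1$ for $|x|\ge1$.
The function $\eta^\flat=\eta-\chi_1z$ has data $(1-\chi)\eta(t_0)$ and solves
\[
\partial_t\eta^\flat=(\cA+A\cJ)\eta^\flat+f^\flat,\qquad
f^\flat=f+(1-\chi)h+V(\chi_1z)+i[\partial_x^2,\chi_1]z-AK\eta^\flat .
\]
The Dirichlet condition gives $|z|_\loc\les Z$. Consequently
\[
\|f^\flat\|_+\les\|f\|_++\|(1-\chi)h\|_2+Z+|A||\eta|_\loc,\qquad
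\|\eta^\flat(t_0)\|_+\les|\eta(t_0)|_\loc .
\]
By Duhamel's formula,
\[
P_c\eta(t)=P_c(\chi_1z(t))+U(t,t_0)\eta^\flat(t_0)
+\int_{t_0}^tU(t,t')f^\flat(t')\,dt' .
\]
The first term is $O_\loc(Z(t))$, and \eqref{U} bounds the other two.
\end{proof}

\end{document}
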